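\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage,colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\DeclareMathOperator{\tr}{tr}
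\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}

\title{Loops of knots and torsion in HOMFLYPT skein modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{HOMFLYPT skein module, torsion, string bracket, quantum Frobenius}
\subjclass[2020]{Primary 57K31; Secondary 17B37, 55P50.}

\begin{document}

\begin{abstract}
Let $M$ be a rational homology $3$-sphere which is not hyperbolic, spherical, or a connected sum of lens spaces. We show that the HOMFLYPT skein module of $M$ has torsion. This disproves Przytycki's freeness conjecture for manifolds without closed incompressible surfaces; the Brieskorn sphere $\Sigma(2,3,7)$ is a counterexample.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In \cite{Pr1,Tu}, Przytycki and Turaev extended the HOMFLYPT polynomial to links in an arbitrary oriented $3$-manifold $M$. Let $R=\Z[v^{\pm1},z^{\pm1}]$. The {\em HOMFLYPT skein module} $\cS_3(M)$ is the $R$-module generated by the isotopy classes of oriented links in $M$, including the empty link, subject to
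$$v^{-1}L_+-vL_-=zL_0,\qquad L\sqcup\bigcirc=\frac{v^{-1}-v}{z}\,L.$$
It is free for the solid torus \cite{HK,Tu}, for handlebodies \cite{Pr2}, and for the lens spaces $L(p,1)$ \cite{GM}. Cornwell \cite{Co} constructed HOMFLYPT polynomials in all lens spaces, building on the power series invariants of Kalfagianni and Lin \cite{KL}. Gilmer and Zhong \cite{GZ} determined the module of a connected sum up to torsion. These results leave open a basic problem:
\vskip.1in
\noindent
\textit{Question:} For which $3$-manifolds does $\cS_3(M)$ have torsion?
\vskip.1in

The expected source of torsion has been embedded essential surfaces; see \cite[Problem 1.92]{Ki} and \cite{Pr3}.

\begin{conjecture}[Przytycki]\label{conj}
Let $M$ be a submanifold of a rational homology sphere which contains no closed oriented incompressible surface. Then $\cS_3(M)$ is free, and is isomorphic to the symmetric algebra over $R$ on the nontrivial conjugacy classes of $\pi_1(M)$.
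\end{conjecture}

We will see that immersed tori already create torsion. Our main result is:

\begin{theorem}\label{thm-main}
Let $M$ be an oriented rational homology $3$-sphere which is not hyperbolic, spherical, or a connected sum of lens spaces. Then the torsion submodule of $\cS_3(M)$ is nonzero. In fact, it is not finitely generated.
\end{theorem}

A rational homology sphere which is Seifert fibered over $S^2$ with three exceptional fibers is irreducible and contains no closed oriented incompressible surface \cite[Chapter VI]{Ja}. This gives:

\begin{corollary}
Conjecture \ref{conj} is false. It fails for every rational homology sphere with infinite fundamental group which is Seifert fibered over $S^2$ with three exceptional fibers, for example $\Sigma(2,3,7)$.
\end{corollary}

The strategy has a parallel in the work of Honda, Tian and Yuan \cite{HTY}, who identified the higher-dimensional Heegaard Floer homology of cotangent fibers with a Hecke algebra. Their argument has two steps. Following Ekholm and Shende \cite{ES}, they use the skein relation to account for the crossings of strands in a $1$-parameter family. They then compute at $z=s-s^{-1}=0$, where strands pass through each other and only homotopy classes survive.

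We apply the skein relation to a family which closes up, so that the contributions of its crossings add up to zero. The specialization $z=0$ is not directly available, since $z$ is invertible in $R$. We therefore cable the moving knot in such a way that the cost of a crossing becomes $s^\ell-s^{-\ell}$, and compute where this quantity vanishes. No holomorphic curves are needed. Instead we rely on:
\begin{enumerate}
\item Morton's formula for passing a strand through a power sum cable \cite{Mo1};
\item the quantum Frobenius map for $GL_n$, together with the cohomology of the small quantum group, due to Ginzburg and Kumar \cite{GK};
\item the string bracket of Chas and Sullivan \cite{CS}.
\end{enumerate}

We work with the framed skein module $\cS(M)$, which is isomorphic to $\cS_3(M)$ for a rational homology sphere. Given a loop $\ba$ of framed knots and a link $L$, item (1) produces a torsion element $D_\ell(L)\in\cS(M)$. The main difficulty is to show that it can be nonzero. For this we use (2) to construct an evaluation map. In the next statement, $K^{[\ell]}$ is the cable of a knot $K$ by the $\ell$th power sum in $n$ variables; see Section \ref{sub-definition}.

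\begin{theorem}\label{thm-F}
Let $M$ be a closed connected oriented $3$-manifold and let $\rho\colon\pi_1(M)\to GL_n(\C)$ be an irreducible representation with finite image. Let $\ell>n$ be an odd prime and $\zeta=e^{2\pi i/\ell}$, and view $\C$ as an $R$-module via $v=\zeta^{-n}$, $z=\zeta-\zeta^{-1}$. Then there is a nonzero $R$-linear map $\cF\colon\cS(M)\to\C$ such that, for every framed link $L\cup K$ with $K$ a knot,
\begin{equation}\label{eq-eigen}
\cF(L\cup K^{[\ell]})=\tr\rho(K)\cdot\cF(L).
\end{equation}
\end{theorem}

We then show that $\cF$ detects one of the torsion elements whenever $\tr\rho$ does not vanish on the string bracket of $\ba$ with some knot. Geometrization and conjugacy separability supply suitable $\ba$ and $\rho$.

\begin{remark}
The transparency of power sum cables at roots of unity is due to Bonahon--Wong \cite{BW} and Bonahon--Higgins \cite{BH}. The closest relatives of Theorem \ref{thm-F} are the results of Frohman, Kania-Bartoszynska and L\^e \cite{FKL} for the Kauffman bracket, and the Azumaya and invertibility theorems of \cite{GJS,Kin}. We do not use them, since we need a map which is defined on links and is nonzero on some link. For torsion in Kauffman bracket skein modules, see \cite{BD,Ka}.
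\end{remark}

Theorem \ref{thm-main} makes no claim about the excluded manifolds. Some exclusion is necessary, in view of \cite{GM}.

\begin{question}
Does $\cS_3(M)$ have torsion when $M$ is a nontrivial connected sum of lens spaces?
\end{question}

\noindent
\textit{Organization:} Section \ref{sec-skein} constructs the torsion elements. Section \ref{sec-quantum} collects what we need about quantum groups and proves a projectivity statement. In Section \ref{sec-ev} we prove Theorem \ref{thm-F} and deduce a criterion for torsion. In Section \ref{sec-bracket} we verify the criterion and prove Theorem \ref{thm-main}.

\section{HOMFLYPT skein modules}\label{sec-skein}

We recall the framed skein module and Morton's formula in Section \ref{sub-review}, and apply the formula to closed families in Section \ref{sub-loops}.

\subsection{Review of framed skein theory}\label{sub-review}

From now on, links and tangles are oriented and framed.

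\begin{definition}
The framed skein module $\cS(M)$ is the $R$-module generated by the isotopy classes of links in $M$, subject to the following relations: $L_+-L_-=zL_0$; a positive twist in the framing multiplies a link by $v^{-1}$; and a split $0$-framed unknot multiplies it by $(v^{-1}-v)/z$.
\end{definition}

\begin{lemma}\label{lem-framing}
If $M$ is a rational homology sphere, then $\cS(M)\cong\cS_3(M)$.
\end{lemma}

\begin{proof}
Let $w(L)$ be the floor of the rational linking number of $L$ with its framing push-off. Then $w(L_\pm)=w(L_0)\pm1$, and a positive twist increases $w$ by $1$. Hence $L\mapsto v^{-w(L)}L$ identifies the two presentations.
\end{proof}

Write $\{k\}=s^k-s^{-k}$, and let $\widetilde R$ be the ring obtained from $\Z[v^{\pm1},s^{\pm1}]$ by inverting $\{k\}$ for all $k\geq1$. It is an $R$-algebra via $z=\{1\}$.

Consider the skein algebra of the annulus over $\widetilde R$. Let $\mathsf{h}_k$ be the closure of the symmetrizing idempotent of the Hecke algebra on $k$ strands. The {\em power sums} $P_m$ are defined by
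\begin{equation}\label{eq-P}
\sum_{m\geq1}\frac{P_m}{m}t^m=\log\Big(1+\sum_{k\geq1}\mathsf{h}_kt^k\Big).
\end{equation}
Next allow one endpoint on each boundary circle of the annulus. Let $P_m^\pm$ be the union of $P_m$ and a radial arc, which is placed above or below $P_m$ so that it crosses the core with sign $\pm$. Let $\sigma^m$ be the arc without crossings which spirals $m$ times in the direction of the core.

\begin{theorem}[Morton {\cite[Section 4]{Mo1}}; see also \cite{Mo2}]\label{thm-Morton}
Over $\widetilde R$ we have $P_m^+-P_m^-=\{m\}\,\sigma^m$.
\end{theorem}

For $m=1$ this is the skein relation.

\subsection{Loops of knots}\label{sub-loops}

A {\em loop of knots} is an isotopy $\ba=\{\alpha_t\}_{t\in[0,1]}$ of framed knots in $M$ with $\alpha_0=\alpha_1$. It sweeps out a map from a torus to $M$. Let $L$ be a link in general position with respect to $\ba$. Then $\alpha_t$ meets $L$ at finitely many times $t\in(0,1)$, and at each of them a single crossing change occurs. We refer to these events as the {\em crossings} of $\ba$ with $L$. For a crossing $x$, we set $\sgn(x)=1$ if the change is from negative to positive, and $\sgn(x)=-1$ otherwise. For one of the two orientations of the torus, this is its intersection sign with $L$.

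Suppose $x$ occurs at time $t$. Use the framing to identify a thin neighborhood of $\alpha_t$ with a thickened annulus, so that $L$ meets it in a radial arc. Let $L^{(m)}_x$ be the result of replacing this arc of $L$ by $\sigma^m$. If $L=\beta$ is a knot, we write $\alpha*_x\beta$ for the product of the loops $\alpha_t$ and $\beta$ based at their common point.

\begin{definition}
Let $\widehat\pi$ be the set of conjugacy classes of $\pi_1(M)$. We set
$$D_m(L)=\sum_x\sgn(x)\,L_x^{(m)}\in\cS(M),\qquad [\ba,\beta]=\sum_x\sgn(x)\,[\alpha*_x\beta]\in\Z\widehat\pi.$$
\end{definition}

The second sum is the string bracket \cite{CS} of $\ba$ and $\beta$.

\begin{lemma}\label{lem-torsion}
The element $D_m(L)$ is annihilated by a nonzero polynomial in $\Z[z]$.
\end{lemma}

\begin{proof}
Follow the union of $L$ and a thin $P_m$-cable of $\alpha_t$ as $t$ goes from $0$ to $1$. Its class in $\cS(M)\otimes_R\widetilde R$ is constant between crossings. At a crossing $x$ it changes by $\sgn(x)\{m\}L_x^{(m)}$, by Theorem \ref{thm-Morton}. The total change is zero, so $D_m(L)$ vanishes over $\widetilde R$.

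Now $\Z[v^{\pm1},s^{\pm1},z^{-1}]$ is free over $R$ with basis $1,s$, and $\widetilde R$ is its localization at the elements $\{k\}^2\in\Z[z]$. Hence a product of these elements annihilates $D_m(L)$.
\end{proof}

\section{Quantum groups at roots of unity}\label{sec-quantum}

Fix $n\geq1$, an odd prime $\ell>n$, and $\zeta=e^{2\pi i/\ell}$. Let $G=GL_n(\C)$.

\subsection{Review of quantum $GL_n$}

Set $q=\zeta e^\tau\in\C[[\tau]]$. Let $U_q$ be Lusztig's divided power form of the quantum enveloping algebra of $\mathfrak{gl}_n$ over $\C[[\tau]]$, and let $U=U_q/\tau U_q$. Modules over $U_q$ and $U$ are assumed to be free of finite rank over the ground ring, of type $1$, and with weights in $\Z^n$. The {\em degree} of a weight is the sum of its coordinates.

These modules form ribbon categories \cite{CP}. With $s=q$, the $R$-matrix is
\begin{equation}\label{eq-R}
\cR=\Big(\sum_{\nu,\nu'}q^{\nu\cdot\nu'}1_\nu\otimes1_{\nu'}\Big)\prod_{i<j}\Big(\sum_{k\geq0}q^{k(k-1)/2}\{1\}\cdots\{k\}\,E_{ij}^{(k)}\otimes F_{ij}^{(k)}\Big).
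\end{equation}
Here $1_\nu$ is the projection to weight $\nu$, the elements $E_{ij}^{(k)},F_{ij}^{(k)}$ are the divided powers of the root vectors, and the product is suitably ordered. The Reshetikhin--Turaev invariant \cite{RT} of tangles colored by the vector representation $V$ satisfies the framed skein relations with $z=q-q^{-1}$ and $v=q^{-n}$. A {\em word} is a tensor product of copies of $V$ and $V^*$.

Let $\fu\subset U$ be the small quantum group, with counit $\varepsilon$. Since $\ell$ is prime to $n$, it is the tensor product of the small quantum group of $\mathfrak{sl}_n$ and $\C[\Z/\ell]$. We use the following known results.

\begin{enumerate}
\item[(Q1)] \cite{Lu} The quantum Frobenius map identifies the tensor category of finite-dimensional rational $G$-modules with that of the $U$-modules on which $\fu$ acts trivially. It multiplies weights by $\ell$. The braiding of such a module with any $U$-module is the flip. For a $U$-module $X$, the invariants $X^\fu$ form a submodule and the coinvariants $X_\fu$ form a quotient module, so both are $G$-modules.

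\item[(Q2)] \cite{PW,Ta} Let $\cA\subset U^*$ be the Hopf algebra of matrix coefficients. Then $\C[G]$ is a central Hopf subalgebra of $\cA$, over which $\cA$ is free of finite rank. The quotient of $\cA$ by the ideal generated by the functions vanishing at $1\in G$ is $\fu^*$.

\item[(Q3)] \cite{APW,An,DPS} The category of $U$-modules has enough projectives. They are projective over $\fu$ and are tilting. As $\ell>n$, they are therefore summands of direct sums of words. Every $U$-morphism between words is a linear combination of $V$-colored tangles.

\item[(Q4)] \cite{Ly} The Hopf algebra $\fu$ is ribbon and factorizable, and restriction from $U$ to $\fu$ is a ribbon functor. Factorizability means that the Drinfeld map $\fu^*\to\fu$, $\phi\mapsto(\phi\otimes1)(\cR_{21}\cR)$, is bijective. There is a nonzero two-sided integral $\Lambda\in\fu$, unique up to scale and fixed by the antipode. If $\lambda\in\fu^*$ is a nonzero right integral, then $\lambda(\Lambda)\neq0$ and the Drinfeld map takes $\lambda$ to a nonzero multiple of $\Lambda$.

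\item[(Q5)] \cite{GK,BNPP} The algebra $\Ext^*_\fu(\C,\C)$ is generated by $\Ext^2_\fu(\C,\C)$, which is isomorphic to $\mathfrak{sl}_n^*$ as a $G$-module. For finite-dimensional $\fu$-modules $X$ and $Y$, the module $\Ext^*_\fu(X,Y)$ is finitely generated over this algebra.
\end{enumerate}

\subsection{The fibers of the Frobenius map}

For $g\in G$, let $\mathfrak m_g\subset\C[G]$ be its maximal ideal. We set
$$\cA_g=\cA/\mathfrak m_g\cA,\qquad \cH_g=(\cA_g)^*\subset\cA^*.$$
The algebra $\cA^*$ acts on every $U$-module and commutes with all $U$-morphisms. On any finite collection of modules, each of its elements acts as some element of $U$. By (Q2), $\cH_g$ is a nonzero finite-dimensional coalgebra, and
$$\cH_1=\fu,\qquad\cH_g\cH_{g'}\subset\cH_{gg'},\qquad S(\cH_g)=\cH_{g^{-1}},$$
where $S$ is the antipode. Moreover,
\begin{equation}\label{eq-acts}
\text{$h\in\cH_g$ acts on a $G$-module by $\varepsilon(h)g$.}
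\end{equation}

For a finite subgroup $\Gamma\subset G$, the sum $\cH_\Gamma=\bigoplus_{g\in\Gamma}\cH_g$ is dual to the quotient of $\cA$ by a Hopf ideal. Hence it is a finite-dimensional Hopf algebra, and every linear form on it is a matrix coefficient of a $U$-module. It is ribbon, with the $R$-matrix and ribbon element of $\fu$, because the braiding and the twist are $U$-morphisms.

\begin{lemma}\label{lem-unimodular}
The element $\Lambda$ is central in $\cH_\Gamma$, and $\cH_\Gamma$ is unimodular.
\end{lemma}

\begin{proof}
For each $g\in G$ choose $h_g\in\cH_g$ with $\varepsilon(h_g)=1$. On a $U$-module $X$, the element $\Lambda$ acts through a map $X_\fu\to X^\fu$ between $G$-modules. By \eqref{eq-acts}, the element $h_g\Lambda h_{g^{-1}}\in\fu$ acts through the conjugate of this map by $g$. It is therefore an integral, and equals $\chi(g)\Lambda$ for a homomorphism $\chi\colon G\to\C^\times$. Since $\Lambda$ preserves degrees, $\chi$ is trivial on scalar matrices. The group $PGL_n(\C)$ is perfect, so $\chi=1$.

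Thus $X_\fu\to X^\fu$ is $G$-equivariant, and $h\Lambda=\varepsilon(h)h_g\Lambda=\Lambda h$ for all $h\in\cH_g$. It follows that $\sum_{g\in\Gamma}h_g\Lambda$ is a two-sided integral of $\cH_\Gamma$.
\end{proof}

Give $\cA$ the coadjoint action, for which the matrix coefficient maps $X^*\otimes X\to\cA$ are $U$-linear. Its restriction to $\fu$ descends to each $\cA_g$.

\begin{proposition}\label{prop-projective}
If $g_1,\dots,g_r\in G$ generate an irreducible subgroup, then $\bE=\cA_{g_1}\otimes\cdots\otimes\cA_{g_r}$ is a projective $\fu$-module.
\end{proposition}

\begin{proof}
Let $Q$ be a $U$-module, with coaction $y\mapsto y_{(0)}\otimes y_{(1)}\in Q\otimes\cA$. Define
$$c_Q\colon\cA\otimes Q\to Q\otimes\cA,\qquad\phi\otimes y\mapsto y_{(0)}\otimes\phi\,y_{(1)}.$$
This map is $U$-linear. Indeed, on the matrix coefficients of $X$ it is induced by the coevaluation
$$X^*\otimes X\otimes Q\to Q\otimes Q^*\otimes X^*\otimes X\otimes Q=Q\otimes(X\otimes Q)^*\otimes(X\otimes Q).$$
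It descends to a $\fu$-linear map $c_Q\colon\cA_g\otimes Q\to Q\otimes\cA_g$. The braiding of $\fu$-modules gives a second such map $c'_Q$. Both are natural in $Q$ and are the identity for $Q=\C$.

Let $\eta\colon Q\to\C$ be $\fu$-linear. It factors through the $G$-module $Q_\fu$, so $\eta(y_{(0)})y_{(1)}$ lies in $\C[G]$, and its image in $\cA_g$ is the scalar $\eta(gy)$. Hence
\begin{equation}\label{eq-two}
(\eta\otimes1)c_Q=1\otimes\eta g,\qquad(\eta\otimes1)c'_Q=1\otimes\eta,
\end{equation}
where the second equality is the naturality of the braiding.

Now let $Q_\bullet\to\C$ be a resolution by projective $U$-modules. It computes $\Ext^*_\fu(\C,\C)$ together with its $G$-action. The maps $c$ and $c'$ are chain maps between two projective resolutions of the $\fu$-module $\cA_g$, and both lift the identity. They are therefore homotopic. By \eqref{eq-two},
$$1\otimes(\eta-\eta g)=0\ \text{ in }\Ext^2_\fu(\cA_g,\cA_g)\quad\text{for all }\eta\in\Ext^2_\fu(\C,\C).$$
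Using the braiding to move $\cA_{g_i}$ to the last position, we see that every $\eta-\eta g_i$ maps to zero in $\Ext^2_\fu(\bE,\bE)$. These classes span $\mathfrak{sl}_n^*$, since no nonzero element of $\mathfrak{sl}_n$ commutes with all the $g_i$.

By (Q5), the positive degree part of $\Ext^*_\fu(\C,\C)$ annihilates $\Ext^*_\fu(\bE,Y)$, and so the latter is finite-dimensional for every simple module $Y$. Thus $\bE$ has finite projective dimension. Since $\fu$ is self-injective, $\bE$ is projective.
\end{proof}

\section{The evaluation map}\label{sec-ev}

Let $M$, $\rho$ and $\ell$ be as in Theorem \ref{thm-F}, and let $\Gamma$ be the image of $\rho$. We first evaluate tangles in a handlebody of a Heegaard splitting. We then impose invariance under handle slides, define $\cF$, and compute it on the torsion elements.

\subsection{Tangles in a handlebody}

Let $\Pi$ be a planar rectangle with $r$ bands attached side by side along its top edge, each in the shape of a cap. Let $H=\Pi\times[0,1]$, and let $\partial_0H\subset\partial H$ be the disk over the bottom edge. We present $M$ by attaching $2$-handles to $H$ along disjoint curves $b_1,\dots,b_r\subset\partial H\setminus\partial_0H$ with connected complement, and then one $3$-handle. Let $g_i\in\Gamma$ be the holonomy of $\rho$ along the $i$th band, traversed from right to left. Then
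$$\bE=\cA_{g_1}\otimes\cdots\otimes\cA_{g_r}$$
is projective over $\fu$ by Proposition \ref{prop-projective}.

Let $T$ be a tangle in $H$ colored by $U$-modules, with ends on a fixed horizontal line in $\partial_0H$. Let $Y_T$ be the tensor product of the modules at its ends. After an isotopy, $T$ consists of parallel strands in each band and a tangle over the rectangle. The latter gives a $U$-morphism $Y_T\to\bigotimes_i(X_i^*\otimes X_i)$, where $X_i$ is the total color of the $i$th band. Composing with the matrix coefficient maps, we get a $\fu$-linear map
$$Z(T)\colon Y_T\to\bE.$$
The pairing of $Z(T)$ with $h_1\otimes\cdots\otimes h_r\in\bigotimes_i\cH_{g_i}$ is the Reshetikhin--Turaev evaluation of the diagram, with $h_i$ acting on $X_i$. Crossings, cups and caps are $U$-morphisms, so they can be moved past $h_i$. Hence $Z(T)$ is an isotopy invariant. For a link $L$, we view $Z(L)$ as an element of $\bE^\fu$. Note that $Z(\varnothing)=1\otimes\cdots\otimes1\neq0$.

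Choose a projective $U$-module $X$ whose matrix coefficients span $\cH_\Gamma^*$. Let $T_0$ consist of the cores of the bands, extended down to $\partial_0H$ and colored by $X$. Then $Z(T_0)$ is surjective.

We will compute $Z$ with beads, as in \cite{He,KR}. Crossings carry the legs of $\cR^{\pm1}$, and cups and caps carry powers of the pivotal element. The element $h_i$ is distributed over the strands of its band by the iterated coproduct, with the antipode applied on the strands which run backwards. The beads are multiplied along each component, and the product is evaluated in the color of that component, by a trace if the component is closed. All beads except those from the $h_i$ lie in $\fu$. Therefore, writing products of paths in the same order as products of beads,
\begin{equation}\label{eq-grading}
\text{the product of the beads along a component $K$ lies in $\cH_{\rho(K)}$.}
\end{equation}

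\begin{lemma}\label{lem-span}
The elements $Z(L)$, for $V$-colored links $L\subset H$, span $\bE^\fu$.
\end{lemma}

\begin{proof}
Let $(X^*\otimes X)_0$ be the summand of degree zero. The other summands have zero image in $\cA$, so $(X^*\otimes X)_0^{\otimes r}\to\bE$ is surjective. This map splits, as $\bE$ is projective. Hence each $e\in\bE^\fu$ is the image of an element $y$ of the $G$-module $N=((X^*\otimes X)_0^{\otimes r})^\fu$. Scalar matrices act trivially on $N$.

Since $\rho$ is irreducible, the conjugation orbit of $\mathbf g=(g_1,\dots,g_r)$ is closed in $G^r$ and is isomorphic to $PGL_n(\C)$. There is thus an equivariant map from this orbit to $N$ which takes $\mathbf g$ to $y$. As $G$ is reductive, it extends to an element of $(N\otimes\C[G]^{\otimes r})^G$, and this element lifts to $(N\otimes(Y^*\otimes Y)^{\otimes r})^G$ for some $G$-module $Y$. By (Q1) we may reorder the factors. The result is a $U$-invariant vector in
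$$\big((X\otimes Y)^*\otimes(X\otimes Y)\big)^{\otimes r}.$$
Its image in $\bE$ is $e$, because the matrix coefficients of $Y$ are evaluated at $g_i$ in $\cA_{g_i}$.

The module $X\otimes Y$ is projective, and so is a summand of a direct sum of words. Hence $e$ is a sum of images of $U$-invariant vectors in modules $\bigotimes_i(X_i^*\otimes X_i)$, where the $X_i$ are words. By (Q3), these vectors are linear combinations of $V$-colored tangles over the rectangle. Closing them up along the bands gives the required links.
\end{proof}

\subsection{Attaching the $2$-handles}

We now also allow closed {\em red} components, which are evaluated by the rule of Hennings. The extension of $\lambda$ by zero is a right integral on $\cH_\Gamma$. By Lemma \ref{lem-unimodular}, its shift $\mu$ by the pivotal element is a trace on $\cH_\Gamma$, invariant under the antipode. On a red component we use $\mu$ in place of the trace of a module. This rule has the following properties \cite{He,KR,DGP}:
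\begin{enumerate}
\item[(H1)] $Z$ is an isotopy invariant.
\item[(H2)] $Z$ is unchanged when any strand slides over a red component.
\item[(H3)] A $0$-framed red meridian of a strand is equivalent to a bead $\kappa\Lambda$ on that strand, where $\kappa\neq0$ is a constant.
\end{enumerate}
The beads $h_i$ do not affect the usual proofs. Property (H1) is the trace property of $\mu$. Property (H2) follows from $(\lambda\otimes1)\Delta(h)=\lambda(h)1$, since doubling a component applies the coproduct $\Delta$ to its beads. Property (H3) is local and is part of (Q4).

Let $\Sigma\subset H$ be a parallel copy of $\partial H\setminus\partial_0H$ with boundary in $\partial_0H$. It cuts $H$ into a collar, which we take to contain $\Sigma$, and a smaller copy $H'$ of $H$. We identify tangles in $H'$ with tangles in $H$. The ends of a tangle in the collar are always placed to the right of $H'$.

\begin{lemma}\label{lem-collar}
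Let $C$ be a colored tangle in the collar, possibly with red components. There is a linear map $\Phi_C\colon\bE\otimes Y_C\to\bE$ such that
$$Z(T\cup C)=\Phi_C\circ(Z(T)\otimes1)$$
for all tangles $T\subset H'$ colored by $U$-modules. If $C$ has no red components, then $\Phi_C$ is $\fu$-linear.
\end{lemma}

\begin{proof}
Shrink $H'$ to the union of a small box at the bottom edge and $r$ thin bands. Outside the box, $T$ is evaluated in the same way as the cores of these bands, colored by the $X_i$. Fix an element of $\bE^*$ and a vector of $Y_C$. Multiply the beads along each core, and evaluate the beads on $C$. By \eqref{eq-grading}, the result lies in $\bigotimes_i\cH_{g_i}=\bE^*$, and it does not depend on $T$. This defines the transpose of $\Phi_C$. For the last claim, note that $Z(T_0)$ and $Z(T_0\cup C)$ are $\fu$-linear and that $Z(T_0)$ is surjective.
\end{proof}

The next construction is in the spirit of Roberts' chain-mail \cite{Ro}; compare also the handle attachments of \cite{CGHP}.

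\begin{proposition}\label{prop-phi}
There is a nonzero $\fu$-linear map $\varphi\colon\bE\to\C$ such that $\varphi\circ Z(T)$ is unchanged when a strand of $T$ slides along one of the curves $b_j$.
\end{proposition}

\begin{proof}
{\em Step 1. Construction.} Let $\mathbf b$ be the copy of $b_1\cup\dots\cup b_r$ on $\Sigma$, colored red and framed by $\Sigma$. Let $\mathbf m$ consist of one $0$-framed red meridian of each component of $\mathbf b$. Since $\rho(b_j)=1$, the beads on $b_j$ multiply to elements $a\in\fu$. By (H3) and the centrality of $\Lambda$, the meridian replaces $\mu(a)$ by $\kappa\mu(a\Lambda)=\kappa\lambda(\Lambda)\varepsilon(a)$. Applying $\varepsilon$ to the beads of a component erases that component. Hence
\begin{equation}\label{eq-cancel}
Z(\mathbf b\cup\mathbf m)=(\kappa\lambda(\Lambda))^rZ(\varnothing)\neq0.
\end{equation}

The link $\mathbf m$ meets $\Sigma$ in $2r$ points. As $\Sigma\setminus\mathbf b$ is connected, an isotopy which preserves $\Sigma$ and fixes $\mathbf b$ brings all of them next to the right-hand point where $\Sigma$ meets the line of endpoints. We may then assume that $\mathbf m$ passes through $\Sigma$ in $2r$ nested cups at the bottom of the diagram. Deleting the cups leaves a tangle $T_1$ in $H'$ and a tangle $T_2$ in the collar. Color both by $X$. Since $\mu$ is a linear combination of matrix coefficients of $X$, the element \eqref{eq-cancel} is a linear combination of values of $Z(T_1\cup\mathbf b\cup T_2)$. Therefore $\Phi_{\mathbf b\cup T_2}\neq0$.

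Choose $y\in Y_{T_2}$ and $\xi\in\bE^*$ so that
$$\varphi(e)=\xi\big(\Phi_{\mathbf b\cup T_2}(e\otimes y)\big)$$
is not identically zero. A slide of $T\subset H'$ along $b_j$ is a slide over a red component of $T\cup\mathbf b\cup T_2$. By (H2) and Lemma \ref{lem-collar}, it does not change $\varphi\circ Z(T)$.

\vskip.1in\noindent
{\em Step 2. Linearity over $\fu$.} Let $M^\circ$ be the union of $H$ and the $2$-handles. By general position with respect to the cocores, $\varphi\circ Z(T)$ depends only on the isotopy class of $T$ in $M^\circ$.

Let $T'$ be the union of $T_0$ and a small $X$-colored cap to its left, so that $Y_{T'}=X^*\otimes X\otimes Y_{T_0}$. Let $T''$ be obtained from $T'$ by letting the right leg of the cap encircle all the ends of $T_0$ once, so that $Z(T'')=Z(T')\circ(1\otimes\cR_{21}\cR)$. The boundary of $M^\circ$ is a sphere. We can therefore pull the encircling arc off over the back of this sphere. This creates opposite full twists at the two ends of the cap, which cancel. Thus $T'$ and $T''$ are isotopic in $M^\circ$, and $\varphi\circ Z(T'')=\varphi\circ Z(T')$.

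The map $Z(T_0)$ is $\fu$-linear and surjective, and the matrix coefficients of $X$ span $\fu^*$. So the last equality says that $\varphi(ae)=\varepsilon(a)\varphi(e)$ for all $e\in\bE$ and all $a$ in the image of the Drinfeld map. This image is $\fu$ by (Q4).
\end{proof}

\subsection{The definition}\label{sub-definition}

The action of $\Lambda$ gives an isomorphism from the coinvariants to the invariants of a free $\fu$-module, and hence of any projective one. We can therefore define a nonzero linear map
$$f\colon\bE^\fu\to\C,\qquad f(\Lambda e)=\varphi(e).$$
For a link $L\subset H$ colored by $V$, we set $\cF(L)=f(Z(L))$.

We also define the cable in Theorem \ref{thm-F}. Write the power sum $p_\ell$ in $n$ variables as an integer polynomial in the elementary symmetric functions $e_1,\dots,e_n$. Replace $e_k$ by the closure of the antisymmetrizing idempotent on $k$ strands, and insert the resulting pattern along a knot $K$. Since $k\leq n<\ell$, this gives a linear combination $K^{[\ell]}$ of links with coefficients in $\C[[\tau]]$. We set $\tau=0$ when we apply $\cF$.

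The cable $K^{[\ell]}$ is evaluated by coloring $K$ with the corresponding integer combination of tensor products of exterior powers of $V$. Let $\tr_p$ be the trace of this virtual module. Let $W$ be the $G$-module $\C^n$, viewed as a $U$-module. Its character is also $p_\ell$. Since characters determine composition factors,
\begin{equation}\label{eq-trace}
\tr_p(a)\equiv\tr_W(a)\pmod\tau\qquad\text{for all }a\in U_q.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-F}]
The map $\cF$ satisfies the skein relations in $H$. It is nonzero by Lemma \ref{lem-span}. To see that it descends to $\cS(M)$, it suffices to check invariance under a slide of a link $L$ along some $b_j$. By general position we may assume that $L$ and the band of the slide lie in the collar. Choose $y_0\in Y_{T_0}$ with $\Lambda\cdot Z(T_0)y_0=Z(\varnothing)$. By Lemma \ref{lem-collar},
$$Z(L)=\Phi_L(Z(\varnothing))=\Lambda\cdot\Phi_L(Z(T_0)y_0)=\Lambda\cdot Z(T_0\cup L)y_0.$$
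Hence $\cF(L)=\varphi(Z(T_0\cup L)y_0)$ for every link $L$ in the collar. The right-hand side is unchanged by the slide, by Proposition \ref{prop-phi}.

To prove \eqref{eq-eigen}, move $L\cup K$ into $H$. By \eqref{eq-trace} we may color $K$ by $W$. By \eqref{eq-acts} and \eqref{eq-grading}, a product $h$ of beads along $K$ then acts by $\varepsilon(h)\rho(K)$. Thus $Z(L\cup K^{[\ell]})=\tr\rho(K)\,Z(L)$.
\end{proof}

\subsection{The crossing formula}

By \eqref{eq-eigen}, a crossing change between two cables does not affect $\cF$. We now compute its effect to first order in $\tau$. This is a skein version of the computation of the Poisson bracket on the center of a quantum group \cite{DKP}.

Extend $f$ to an element $\mathbf k\in\bE^*=\bigotimes_i\cH_{g_i}$. Given finitely many colored diagrams in $H$, choose $\widetilde{\mathbf k}\in U_q^{\otimes r}$ whose reduction modulo $\tau$ acts as $\mathbf k$ on the colors of the bands in all these diagrams. The Reshetikhin--Turaev evaluation over $\C[[\tau]]$, with $\widetilde{\mathbf k}$ inserted on the bands, is an $R$-linear map
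$$\widetilde\cF\colon\cS(H)\to\C[[\tau]],\qquad z=q-q^{-1},\quad v=q^{-n}.$$
It reduces to $\cF$ on the given diagrams. We do not claim that it descends to $M$.

After inverting $\tau$, the map $\widetilde\cF$ is defined over $\widetilde R$. It evaluates the pattern $\mathsf h_k$ as the $k$th symmetric power of $V$. By \eqref{eq-P}, it takes the same value on the $P_\ell$-cable of a component $K$ as on $K^{[\ell]}$.

\begin{lemma}\label{lem-first-order}
Let $\alpha_\pm\cup\beta\cup L$ be links in $H$ which differ only in the sign of one crossing $x$ between the knots $\alpha_\pm$ and $\beta$. If the finite set of diagrams above is large enough, then
$$\widetilde\cF(\alpha_+^{[\ell]}\cup\beta^{[\ell]}\cup L)-\widetilde\cF(\alpha_-^{[\ell]}\cup\beta^{[\ell]}\cup L)\equiv2\ell^2\tau\,\tr\rho(\alpha*_x\beta)\,\cF(L)\pmod{\tau^2}.$$
\end{lemma}

\begin{proof}
Let $\overline U$ be the image of $U_q$ in $\End(V^{\otimes\ell})$. It contains the weight projections. It acts on all the modules which occur in $\tr_p$, and on $W$. Multiply the beads along $\alpha_-$ and $\beta$, starting just before $x$, and evaluate those on $L$. This gives $\Omega\in\overline U\otimes\overline U$ such that the left-hand side equals
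\begin{equation}\label{eq-Omega}
(\tr_p\otimes\tr_p)\big(\Omega\,(\cR_{21}\cR-1)\big).
\end{equation}
As in the proof of \eqref{eq-eigen}, $\Omega$ acts on $W\otimes W$ by $\cF(L)\,\rho(\alpha)\otimes\rho(\beta)$, where the loops are based at $x$.

Let $I\subset\overline U$ be the annihilator of $W$, and let $J$ be the image of $I\otimes I$ in $\overline U\otimes\overline U$. Then $J$ is a two-sided ideal, and it contains $\tau^2$ since $\tau\in I$. By \eqref{eq-trace}, $\tr_p\otimes\tr_p$ maps $J$ into $\tau^2\C[[\tau]]$. It therefore suffices to compute \eqref{eq-R} modulo $J$.

The weights of $W$ are $\ell$ times the standard basis vectors. If $\zeta^{\nu\cdot\nu'}\neq1$, then neither $\nu$ nor $\nu'$ is such a weight, and $1_\nu\otimes1_{\nu'}\in J$. So the first factor of \eqref{eq-R} is congruent to $1+\tau\sum(\nu\cdot\nu')1_\nu\otimes1_{\nu'}$. For $k\neq0,\ell$, both $E_{ij}^{(k)}$ and $F_{ij}^{(k)}$ lie in $I$ for weight reasons. For $k=\ell$, the coefficient is $2\ell^2\tau$ modulo $\tau^2$, because
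$$\{\ell\}\equiv2\ell\tau\pmod{\tau^2},\qquad\prod_{k=1}^{\ell-1}(\zeta^k-\zeta^{-k})=\ell,\qquad\zeta^{\ell(\ell-1)/2}=1.$$
Finally, $E_{ij}^{(\ell)}\otimes F_{ij}^{(\ell)}$ acts on $W\otimes W$ by $e_{ij}\otimes e_{ji}$, where the $e_{ij}$ are the matrix units. Hence $\cR\equiv1+\tau\omega$ modulo $J$, where $\omega$ acts on $W\otimes W$ by
$$\ell^2\sum_ie_{ii}\otimes e_{ii}+2\ell^2\sum_{i<j}e_{ij}\otimes e_{ji}.$$
It follows that $\cR_{21}\cR-1\equiv\tau(\omega+\omega_{21})$, and $\omega+\omega_{21}$ acts on $W\otimes W$ by $2\ell^2$ times the flip. The trace of the composition of $\rho(\alpha)\otimes\rho(\beta)$ with the flip is $\tr\rho(\alpha*_x\beta)$. Substituting into \eqref{eq-Omega} and using \eqref{eq-trace} gives the lemma.
\end{proof}

\begin{proposition}\label{prop-Leibniz}
Let $\ba$ be a loop of knots in $M$, and let $L\cup\beta$ be a link in general position, where $\beta$ is a knot. Take $\beta^{[\ell]}$ to be a thin cable, and extend $D_\ell$ linearly to it. Then
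$$\cF\big(D_\ell(L\cup\beta^{[\ell]})\big)=\tr\rho(\beta)\,\cF(D_\ell(L))+\ell\,\tr\rho([\ba,\beta])\,\cF(L).$$
\end{proposition}

\begin{proof}
The crossings of $\ba$ with $L$ contribute the first term, by \eqref{eq-eigen}. The other crossings come in groups, one for each crossing $x$ of $\ba$ with $\beta$. Write the contribution of such a group to $D_\ell(L\cup\beta^{[\ell]})$ as $\sgn(x)\Theta_x$, with coefficients in $\C[[\tau]]$.

Suppose $x$ occurs at time $t$, and let $\alpha_\pm$ be the nearby knots of the loop for which the crossing with $\beta$ has sign $\pm$. Apply Theorem \ref{thm-Morton} to each strand of the cable of $\beta$. This shows that $\{\ell\}\Theta_x$ is the difference of the $P_\ell$-cables of $\alpha_+$ and $\alpha_-$, each united with $\beta^{[\ell]}\cup L$. The identity holds in a regular neighborhood of the graph $\alpha_t\cup\beta\cup L$, which we can isotope into $H$. By Lemma \ref{lem-first-order},
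$$\{\ell\}\,\widetilde\cF(\Theta_x)\equiv2\ell^2\tau\,\tr\rho(\alpha*_x\beta)\,\cF(L)\pmod{\tau^2}.$$
Dividing by $\{\ell\}$ and setting $\tau=0$ gives $\cF(\Theta_x)=\ell\,\tr\rho(\alpha*_x\beta)\,\cF(L)$. Now sum over $x$.
\end{proof}

\begin{theorem}\label{thm-criterion}
Let $M$ be a closed connected oriented $3$-manifold. If $[\ba,\beta]\neq0$ for some loop of knots $\ba$ and some knot $\beta$, then the torsion submodule of $\cS(M)$ is not finitely generated.
\end{theorem}

\begin{proof}
The fundamental group of a compact orientable $3$-manifold is conjugacy separable \cite{HWZ}. Hence the finitely many conjugacy classes in $[\ba,\beta]$ remain distinct in some finite quotient of $\pi_1(M)$. The irreducible characters of this quotient span its class functions. So there is an irreducible representation $\rho\colon\pi_1(M)\to GL_n(\C)$ with finite image such that $\tr\rho([\ba,\beta])\neq0$.

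Let $\ell>n$ be an odd prime. By Theorem \ref{thm-F} there is a link $L$ with $\cF(L)\neq0$, which we put in general position. By Proposition \ref{prop-Leibniz}, $\cF$ does not vanish on both $D_\ell(L)$ and $D_\ell(L\cup\beta^{[\ell]})$. Hence $\cF(D_\ell(L_\ell))\neq0$ for some link $L_\ell$. By Lemma \ref{lem-torsion}, $D_\ell(L_\ell)$ is a nonzero torsion element.

Suppose the torsion submodule is finitely generated. As $R$ is Noetherian, finitely many of the $D_\ell(L_\ell)$ then generate all the others. By Lemma \ref{lem-torsion}, a single nonzero polynomial in $z$ annihilates all of them. This polynomial vanishes at $2i\sin(2\pi/\ell)$ for infinitely many $\ell$, which is impossible.
\end{proof}

\section{The string bracket of a rational homology sphere}\label{sec-bracket}

It remains to find a nonzero bracket. Related non-cancellation results for orbifolds were proved by Chas and Gadgil \cite{CG}; we give direct arguments. The facts about geometrization and JSJ decompositions used below can be found in \cite{AFW,Ja}.

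\begin{proposition}\label{prop-bracket}
If $M$ is as in Theorem \ref{thm-main}, then $[\ba,\beta]\neq0$ for some loop of knots $\ba$ and some knot $\beta$.
\end{proposition}

\begin{proof}
An isotopy preserves the rational self-linking number. So every loop of unframed knots in $M$ lifts to a loop of framed knots, and we can ignore framings. Every closed oriented surface in $M$ separates. By geometrization, one of the following three cases occurs.

\vskip.1in\noindent
{\em Case 1. $M$ is reducible.} Some prime summand $M_1$ is not a lens space, so $A=\pi_1(M_1)$ is nonabelian. Write $M=M_1\#M_2$ and $\pi_1(M)=A*B$, where $B\neq1$. Choose $a,c\in A$ with $ac\neq ca$, and $1\neq b\in B$.

Let $\alpha_0$ be a knot on the $M_1$ side which represents $c$ and passes close to the connected sum sphere. Swing an arc of $\alpha_0$ once around this sphere, keeping its ends fixed, so that it sweeps out a parallel sphere. This defines $\ba$. Let $\beta$ represent $ab$ and cross the sphere twice. Then $[\ba,\beta]=\pm([acb]-[cab])$. The cyclically reduced words $(ac)b$ and $(ca)b$ are not conjugate in $A*B$.

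\vskip.1in\noindent
{\em Case 2. $M$ is irreducible and contains an incompressible torus $T$.} Then $\pi_1(M)=A*_CB$, where $C=\pi_1(T)$ and $A,B$ are the groups of the two sides. We write $y^g=g^{-1}yg$ and $C_g=\{y\in C\mid y^g\in C\}$, and use additive notation inside $C$.

Consider the JSJ piece of the $A$ side which contains $T$, and choose $a\notin C$ in its fundamental group. Then $a$ is of one of two types:
\begin{enumerate}
\item[(I)] $C_a$ is trivial or cyclic, and $a$ acts on it by $\pm1$;
\item[(II)] $C_a=C$, and $a$ acts on it by $\mathrm{diag}(1,-1)$ in some basis.
\end{enumerate}
Indeed, $C_a=0$ if the piece is hyperbolic, and $C_a$ is the fiber subgroup if the piece is Seifert fibered over a hyperbolic orbifold. The only other possibility is the twisted $I$-bundle over the Klein bottle, which gives (II). Let $C'_a$ be $C_a$ in type (I) and the subgroup fixed by $a$ in type (II). Choose $b\in B$ and define $C'_b$ in the same way.

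The groups $C'_a$ and $C'_b$ are cyclic, while $C/2C$ has three nonzero elements. Hence there is a primitive $c\in C$ with
\begin{equation}\label{eq-c}
c\notin C'_a+2C,\qquad c\notin C'_b+2C.
\end{equation}
Let $\ba$ be the loop which translates a simple curve of class $c$ once around $T$. Let $\beta$ represent $abab$ and cross $T$ four times. Then
$$[\ba,\beta]=\pm2\big([acbab]-[abcab]\big).$$

Suppose the two classes agree. By the conjugacy theorem for amalgamated products \cite[Theorem 4.6]{MKS}, there is $d\in C$ with $d\cdot acbab=abcab\cdot d$ or $d\cdot acbab=ababc\cdot d$. We compare normal forms from left to right. In the first case, set $y=(d^a+c)^b-c$, so that $y^{ab}=d$. Then
\begin{equation}\label{eq-normal}
y,\ y^a,\ y^{ab},\ y^{aba}\in C,\qquad(y^{aba}+c)^b=y+c.
\end{equation}
In the second case, $y=d^a+c$ satisfies \eqref{eq-normal} with $a,b$ interchanged and $c$ replaced by $-c$. So it suffices to rule out \eqref{eq-normal}.

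In both types, $a$ and $b$ act on $C_a$ and $C_b$ as restrictions of automorphisms of $C$ which are the identity modulo $2$. If $b$ is of type (I), then $y^a$ and $y^{aba}+c$ lie in $C_b$, and $y^{aba}\equiv y^a$ modulo $2C$. Thus $c\in C_b+2C$, contrary to \eqref{eq-c}. If $b$ is of type (II), then $c^b-c=y-y^{abab}$. This lies in $4C$, since an automorphism which is the identity modulo $2$ has square equal to the identity modulo $4$. Hence the second coordinate of $c$ in the basis of (II) is even, again contrary to \eqref{eq-c}.

\vskip.1in\noindent
{\em Case 3. $M$ is Seifert fibered over $S^2$, with Euclidean or hyperbolic base orbifold.} The fibers are the orbits of a circle action. The base has a finite regular orbifold cover by a closed oriented surface $F$ of positive genus. Let $Q$ be its deck group and $\widetilde M\to M$ the induced cover. Then $\widetilde M$ is a circle bundle over $F$, and the circle action lifts to it.

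Let $Q_0\subset Q$ be the kernel of the action on $H_1(F)$. Choose $y_1,y_2\in H_1(F)$ with intersection number $y_1\cdot y_2\neq0$ such that, for $g,g'\in Q$,
\begin{equation}\label{eq-generic}
y_1+gy_2=g'(y_1+y_2)\quad\text{only if}\quad g,g'\in Q_0.
\end{equation}
This is possible because we only need to avoid a quadric and finitely many proper linear subspaces. Choose knots $\alpha_0,\beta\subset M$ with closed lifts $\widetilde\alpha,\widetilde\beta$ whose projections to $F$ have classes $y_1,y_2$. Let $\ba$ rotate $\alpha_0$ once by the circle action.

The crossings of $\ba$ with $\beta$ correspond to the intersections of the vertical torus through $\widetilde\alpha$ with the loops $g\widetilde\beta$, $g\in Q$. Up to an overall sign, the signs of the intersections with $g\widetilde\beta$ add up to $y_1\cdot gy_2$. Each corresponding product lifts to a loop whose projection has class $y_1+gy_2$. Conjugation in $\pi_1(M)$ preserves the $Q$-orbit of this class. By \eqref{eq-generic}, the terms of $[\ba,\beta]$ which give the orbit of $y_1+y_2$ have total coefficient $\pm|Q_0|\,(y_1\cdot y_2)\neq0$.
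\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By Proposition \ref{prop-bracket} and Theorem \ref{thm-criterion}, the torsion submodule of $\cS(M)$ is not finitely generated. By Lemma \ref{lem-framing}, the same holds for $\cS_3(M)$.
\end{proof}

\begin{remark}
For $m=1$, the proof of Lemma \ref{lem-torsion} gives $D_1(\beta)=0$. Specialize a HOMFLYPT power series invariant at $v=s^{-N}$. Its constant term at $s=1$ is a homotopy invariant, and must then vanish on $[\ba,\beta]$. So in the manifolds of Theorem \ref{thm-main}, the values of such an invariant on representatives of the homotopy classes cannot be prescribed freely. In Case 3 this conflicts with the Seifert fibered case of the existence theorem of \cite{KL}, as stated in \cite[Theorem 2.1]{Co}. That theorem is not used here, and its atoroidal case is not affected.
\end{remark}

\end{document}
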